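# Whitehead products and higher pseudoisotopies of 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a closed oriented 3-manifold with infinite fundamental group. We prove that the smooth concordance space of $Y$ has rationally nontrivial image in the stable topological concordance space if and only if $Y$ is not aspherical. For a connected sum other than $\mathbb{RP}^3\#\mathbb{RP}^3$, the image has infinite rank on every homotopy group. As an application, the diffeomorphism and homeomorphism groups of $Y\times S^1$, for such a sum $Y$, have homotopy groups of infinite rank in all positive degrees. For irrational ruled surfaces the same holds in all positive even degrees.

## 1. Introduction

### 1.1. Motivation and main results

For a compact manifold $M$, let $C(M)$ be the group of diffeomorphisms of $M\times I$ that fix $M\times 0\cup\partial M\times I$. Put $\mathcal C^{\rm Top}(M)=\operatorname{colim}_m C^{\rm Top}(M\times I^m)$, where $C^{\rm Top}$ is defined using homeomorphisms. This stable space is computed by the algebraic $K$-theory of spaces [WJR]. Igusa's stability theorem [Ig1] makes the stable theory relevant to $\pi_jC(M)$ when $\dim M$ is at least about $3j$. It says nothing in dimensions 3 and 4.

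In these dimensions one has to construct the classes directly. Singh [Si] and Igusa [Ig2] realized the second Hatcher–Wagoner obstruction [HW] on 4-manifolds, and obtained stably nontrivial elements of $\pi_0C(Y)$ for certain reducible 3-manifolds $Y$. Tan [Ta] related these invariants to barbell diffeomorphisms. The classes in [Wa, BG, LXZ] are detected by different methods, based on configuration spaces. To our knowledge, the stable invariants have not been realized on a 3-manifold in any positive degree.

We determine which closed oriented 3-manifolds with infinite fundamental group carry rationally nontrivial stable classes, and we show that such classes occur in arbitrarily high degrees.

**Theorem A.** *The image of $\pi_jC(Y)\to\pi_j\mathcal C^{\rm Top}(Y)$ has infinite rank in each of the following cases.*

1. *$Y=Y_1\#Y_2$ is compact and oriented, $|\pi_1Y_1|\ge3$, $|\pi_1Y_2|\geq 2$, and $j\ge0$ is arbitrary.*
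2. *$Y=S^1\times S^2$ and $j$ is even.*
3. *$Y=\mathbb{RP}^3\#\mathbb{RP}^3$ and $j\equiv2 \pmod 4$.*

**Corollary B.** *Let $Y$ be a closed connected oriented 3-manifold with infinite fundamental group. The map $\pi_*C(Y)\otimes\mathbb Q\to\pi_*\mathcal C^{\rm Top}(Y)\otimes\mathbb Q$ is zero if and only if $Y$ is aspherical.*

The same families give classes on closed 4-manifolds.

**Theorem C.** *The image of $\pi_j\mathrm{Diff}(X)\to\pi_j\mathrm{Homeo}(X)$ has infinite rank in each of the following cases.*

1. *$X=Y\times S^1$, where $Y$ is closed and as in Theorem A(1), and $j\geq1$.*
2. *$X$ is an oriented $S^2$-bundle over a closed oriented surface of positive genus, and $j\ge2$ is even.*

Thus, for these $X$, the identity components of $\mathrm{Diff}(X)$ and $\mathrm{Homeo}(X)$ do not have the homotopy type of finite complexes. For mapping class groups of ruled surfaces see [LWXZ]. We do not settle whether the identity component of $\mathrm{Diff}(X)$ can be homotopy finite for some other closed 4-manifold, and we do not compute the full image in Theorem A.

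### 1.2. The realization theorem

Homology has rational coefficients throughout. Let $X$ be connected and based. We regard $g\in\pi_1X$ and $s\in\pi_2X$ as elements of degrees 0 and 1 in the ring $H_*(\Omega X)$. We use the following notation:

- $\xi\mapsto\bar\xi$ is the anti-involution of $H_*(\Omega X)$ that reverses loops;
- $\iota\colon\Omega X\to LX$ is the inclusion into the free loop space;
- $\Delta\colon H_k(LX)\to H_{k+1}(LX)$ is given by rotating loops.

In Section 2 we recall an invariant $\theta\in H_{k+1}(LX,X)$ of fibre homotopy equivalences over $S^k$. It is the trace of the parametrized Whitehead torsion.

**Theorem 1.1.** *Let $X$ be a compact connected oriented smooth 4-manifold. Suppose that its interior contains $N\times I$, where $N$ is a compact connected oriented 3-manifold with nonempty boundary. Let $k\geq1$, $g\in\pi_1N$ and $s_1,\dots,s_k\in\pi_2N$, and put*
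$$\xi=s_1\cdots s_k\,g\in H_k(\Omega X).$$
*There is a smooth bundle $W\to S^k$ of $h$-cobordisms on $X$, each diffeomorphic to a product, such that*
$$\theta(X\to W)=\pm\Delta\iota_*\xi,\qquad \theta(\partial_1W\to X)=\pm\Delta\iota_*(\xi-\bar\xi).$$
*Here $\partial_1W$ is the bundle of top boundaries, mapped to $X$ by a retraction of $W$.*

Each fibre of $W$ has one 1-handle and one 2-handle, and the attaching circles represent an iterated Whitehead product. Families of this handle type were used by Gay [Ga] and Botvinnik–Watanabe [BW1]. Whitehead products are represented by embeddings in [BW2, §4] and [Ko]. We embed ours by taking graphs of paths, a device found in [Bu]. It works for any number of parameters, so no general position argument is needed.

### 1.3. Organization of the paper

Section 2 collects the facts about torsion that we use. Section 3 computes $\theta$ for bundles with two handles. Theorem 1.1 is proved in Section 4, and Theorems A and C in Section 5. Section 6 lists open problems.

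## 2. Preliminaries on parametrized torsion

Put $R=C_*(\Omega X;\mathbb Q)$. There is a natural isomorphism $HH_*(R)\cong H_*(LX)$ [Go]. Under it, the inclusion of $R$ in the Hochschild complex induces $\iota_*$, and Connes' operator $B$ induces $\Delta$.

Linearization and the Dennis trace give a natural map $A(X)\to K(R)\to HH(R)$. By naturality it takes the assembly map to the inclusion of the constant loops. Let $\mathrm{Wh}^{\rm Top}(X)$ be the cofibre of assembly. We obtain
$$\pi_{k+1}\mathrm{Wh}^{\rm Top}(X)\longrightarrow H_{k+1}(LX,X).\tag{2.1}$$

Let $f\colon E'\to E$ be a fibre homotopy equivalence between bundles of compact topological manifolds over $S^k$, and let $r\colon E\to X$ be a map. Dwyer, Weiss and Williams [DWW] lift the $A$-theory characteristic of each bundle through assembly. The parametrized torsion of $f$ is the difference of the two lifts, compared by means of $f$ [St]. Pushing it forward along $r$ gives a map $S^k\to\Omega\mathrm{Wh}^{\rm Top}(X)$. We apply (2.1) to its component in degree $k$ and call the result $\theta(f)$. Every bundle that maps to $E$ is given the induced map to $X$.

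The following is a consequence of [St, Theorems 1.1 and 1.2] and of the construction of the stabilized torsion in that paper.

**Theorem 2.1** (Steimle).

1. *$\theta$ is homotopy invariant, vanishes on fibrewise homeomorphisms, and is unchanged by taking the product with $I$. It is induced by a map on stabilized structure spaces, so it is additive on their homotopy groups.*
2. *(Composition) $\theta(f\circ f')=\theta(f)+\theta(f')$.*
3. *(Additivity) Suppose $E=E_1\cup_{E_0}E_2$ and $E'=E_1'\cup_{E_0'}E_2'$ are split along subbundles of codimension one, and that $f$ restricts to fibre homotopy equivalences $f_i\colon E_i'\to E_i$. Then $\theta(f)=\theta(f_1)+\theta(f_2)-\theta(f_0)$.*
4. *(Fibred manifolds) If $X\to S^1$ is a bundle, then a family of self-equivalences of $X$ over $S^1$ has $\theta=0$.*

Part (4) is the case $\chi(S^1)=0$ of the formula for the geometric assembly map. By (1), the torsion of the inclusion of the base of an $h$-cobordism defines a homomorphism
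$$\theta\colon\pi_{k-1}C(Y)=\pi_kBC(Y)\longrightarrow H_{k+1}(LY,Y)$$
that factors through $\pi_{k-1}\mathcal C^{\rm Top}(Y)$.

We need two further observations.

**(H)** Suppose that $E_2$ in (3) is a bundle of handles. The contributions of $f_2$ and $f_0$ factor through $\mathrm{Wh}^{\rm Top}$ of a contractible space, which is contractible. Hence $\theta(f)=\theta(f_1)$.

**(S)** Suppose that $E'=E$, and that a homotopy $rf\simeq r$ is given. The two lifts are then the same lift, and their difference is the loop in $A(X)$ defined by the automorphism $f$ over $X$. Hence $\theta(f)$ is the Dennis trace of the induced family of automorphisms of $C_*(E_b;R)$, $b\in S^k$.

For $k\ge1$ we have $\pi_kGL_1(R)=H_k(\Omega X)$. We write $1+\xi$ for the element corresponding to $\xi$.

**Lemma 2.2.** *The map $\pi_kGL_1(R)\to K_{k+1}(R)\to H_{k+1}(LX)$ takes $1+\xi$ to $\pm\Delta\iota_*\xi$. The sign does not depend on $\xi$.*

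*Proof.* The family is the unit $u=1+\epsilon\xi$ of $H^*(S^k)\otimes R$, where $\epsilon$ is the generator of $H^k(S^k)$ and $\epsilon^2=0$. Its trace is $u^{-1}\otimes u$, formed over $H^*(S^k)$. In the normalized Hochschild complex this equals $\pm\epsilon(1\otimes\xi)=\pm\epsilon B\xi$. ∎

## 3. Bundles with two handles

**Definition 3.1.** A *two-handle bundle of index $a$* is a bundle of compact oriented manifolds over $S^k$ of the form
$$W=V\cup H',\qquad V=(U\times I)\cup H,$$
where $H$ and $H'$ are trivial bundles of handles of indices $a$ and $a+1$. We require the following.

- The two handles cancel over the base point of $S^k$.
- The level between the handles is a product $S^k\times Z$, with $Z$ connected.
- The belt sphere of $H$ and the attaching sphere of $H'$ each contain a point of $Z$ that is independent of the parameter.
- Some point $\sigma\in Z$ avoids both spheres for all parameters.

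The first condition makes $U\to W$ a fibre homotopy equivalence. The point $\sigma$ gives a section of $U$ along which the vertical tangent bundle is trivial. The definition is unchanged by turning $W$ upside down.

Let $r\colon W\to X$ be a fibrewise homotopy equivalence that sends $\sigma$ to the base point. Join $\sigma$ to the two marked points by fixed paths in $Z$. These paths give equivalences
$$C_*(V,U;R)\simeq R[a],\qquad C_*(W,V;R)\simeq R[a+1].$$
The boundary operator becomes a map $u\colon S^k\to GL_1(R)$, which we call the *incidence*. We choose the paths and orientations so that $u=1$ at the base point.

**Lemma 3.2.** *If the incidence is $1+\xi$, then $\theta(U\to W)=\pm(-1)^a\Delta\iota_*\xi$. The sign $\pm$ depends only on $k$.*

*Proof.* Let $V'$ be obtained from $U\times I$ by attaching a trivial $a$-handle at $\sigma$, so that $V'\simeq U\vee S^a$ fibrewise. Let $W'\cong U\times I$ be obtained from $V'$ by attaching the standard cancelling handle.

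Choose a fibrewise retraction $\rho\colon W\to U$. Its restriction to $H$, together with the chosen path, is a null-homotopy of the attaching map of $H$. This null-homotopy gives a fibre homotopy equivalence $h\colon V\to V'$ relative to $U$. Under $h$, the map $\rho$ corresponds to the collapse $U\vee S^a\to U$. We may arrange by a homotopy that $h$ preserves the decomposition into collar and handle. Then $\theta(h)=0$ by (H).

Let $\alpha\colon S^a\to V$ be the fibrewise attaching map of $H'$, based by means of the chosen path. Put
$$\varphi=\mathrm{id}_U\vee h\alpha\colon\ U\vee S^a\to U\vee S^a .$$
The handles cancel over the base point, so $\varphi$ is a homotopy equivalence there, and hence on all fibres. The restriction $\rho|_{H'}$ provides a homotopy that makes $\varphi$ a map over $X$.

The map $\varphi$ is the identity on $C_*(U;R)$, and it acts on the quotient $R[a]$ by the incidence. By (S), additivity in $K$-theory and Lemma 2.2,
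$$\theta(\varphi)=\pm(-1)^a\Delta\iota_*\xi .$$

The map $h^{-1}\varphi\colon V'\to V$ carries the attaching map of the standard cancelling handle to $\alpha$, up to homotopy. It therefore extends over the handles to a fibre homotopy equivalence $f\colon W'\to W$ relative to $U$. By (H) and the composition rule,
$$\theta(U\to W)=\theta(f)=\theta(h^{-1}\varphi)=\theta(\varphi).\qquad\blacksquare$$

**Lemma 3.3.** *If $W$ has incidence $1+\xi$, then $W$ turned upside down has incidence $1+\bar\xi$.*

*Proof.* Use the same paths in $Z$ for both decompositions. Poincaré–Lefschetz duality with coefficients in $R$ is natural in oriented bundles. It identifies the two terms of the upside-down handle complex with shifts of the $R$-duals of the original terms. Under this identification the new boundary operator is, up to a constant sign, the adjoint of the old one. The adjoint of multiplication by $u$ is multiplication by $\bar u$. Normalizing at the base point removes the sign. ∎

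## 4. Whitehead products as attaching circles

Attach an orientable 1-handle to $X\times I$ along $X\times1$, away from $N\times I$. Call the result $V$. Its top boundary is $Z=X\#(S^1\times S^3)$.

Adding a tube that runs once over the handle enlarges $N\times I$ to a submanifold $N'\times I\subset Z$, where $N'=N\natural(S^1\times D^2)$. Up to homotopy, the inclusion $N'\times I\to V$ is the obvious map $N\vee S^1\to X\vee S^1$. Let $x$ denote the loop around $S^1$.

### 4.1. Graphs of loops

**Lemma 4.1.** *Every map $\lambda\colon S^k\to\Omega N'$ is represented, up to homotopy, by a family of framed embedded circles in $N'\times I$. All circles in the family have an arc in common.*

*Proof.* Let $N''\subset N'$ be the complement of an open collar of $\partial N'$, and put the base point $p$ on $\partial N''$. We may assume that the loops $\lambda_b$ are smooth, lie in $N''$, and are constant near their endpoints. For every $b$, the graph
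$$t\longmapsto(\lambda_b(t),t)$$
is an embedded arc from $(p,0)$ to $(p,1)$ in $N''\times I$. Close it up by one fixed arc whose interior lies in $(N'\setminus N'')\times I$, and smooth the corners.

The normal bundle of the graph is $\lambda_b^*TN'$. The oriented 3-manifold $N'$ is parallelizable, so these normal bundles have framings that depend continuously on $b$. The framings are independent of $b$ near the endpoints, and we extend them over the fixed arc. Finally, push the circles into the interior. ∎

### 4.2. The commutator family

Let $F_N$ be the homotopy fibre of the collapse $N\vee S^1\to N$. The loop $x$ lies in $\Omega F_N$, and $\Omega N$ acts on $\Omega F_N$ by conjugation.

Represent $s_i$ by $\gamma_i\colon S^1\to\Omega N$, and form the iterated commutator
$$c=[\gamma_1,[\gamma_2,\dots,[\gamma_k,\,gxg^{-1}]\dots]].$$
This family of loops is Brunnian: it becomes trivial as soon as one of the $\gamma_i$ is the constant loop. As usual for Samelson products, it is therefore defined on the smash product of the parameter circles. We obtain a based map $c\colon S^k\to\Omega F_N$, which is adjoint to an iterated Whitehead product.

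Put $\lambda=c\cdot x$, regarded as a family of loops in $N'\simeq N\vee S^1$.

*Proof of Theorem 1.1.* Apply Lemma 4.1 to $\lambda$, and attach a 2-handle to $V$ along each of the resulting framed circles. This gives a smooth bundle $W\to S^k$.

Over the base point, the attaching circle is homotopic to $x$. Homotopic circles in a 4-manifold are isotopic, so the handles cancel. Thus every fibre is a product, and $W$ is a two-handle bundle of index 1. Since $\lambda$ takes values in $\Omega F_N$, the collapse $V\to X$ extends over the 2-handles to a retraction $r\colon W\to X$.

We compute the incidence. The homotopy fibre $F$ of $X\vee S^1\to X$ is $\Sigma(\Omega X_+)$, so its reduced chain complex is $R[1]$. The boundary of a 2-handle is the image of its attaching loop under the Hurewicz map
$$D\colon\Omega F\longrightarrow\Omega^\infty R .$$
This map takes products of loops to sums, takes conjugation by $\Omega X$ to left multiplication, and satisfies $D(x)=1$. Hence
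$$D([\gamma,y])=\gamma D(y)-D(y),\qquad D(gxg^{-1})=g .$$
By induction, $D\circ c$ represents $\pm s_1\cdots s_kg=\pm\xi$. So the incidence is $1\pm\xi$, and Lemma 3.2 gives the first formula.

Upside down, $W$ is a two-handle bundle of index 3. By Lemma 3.3 its incidence is $1\pm\bar\xi$, with the same sign. Let $i_0\colon X\to W$ and $i_1\colon\partial_1W\to W$ be the inclusions. Since $ri_0=\mathrm{id}$, the composition rule gives
$$\theta(ri_1)=\theta(i_1)-\theta(i_0).$$
Both indices are odd, so Lemma 3.2 gives $\theta(ri_1)=\pm\Delta\iota_*(\xi-\bar\xi)$. ∎

## 5. Proofs of the main results

### 5.1. A nonvanishing criterion

For $g\in\pi_1X$, let $L_gX$ be the component of $LX$ that contains $g$. The group $H_*(LX,X)$ contains the direct sum of the groups $H_*(L_gX)$, taken over the nontrivial conjugacy classes. For $\xi=s_1\cdots s_kg$, the class $\Delta\iota_*\xi$ lies in $H_*(L_gX)$, and $\Delta\iota_*\bar\xi$ lies in $H_*(L_{g^{-1}}X)$.

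Let $X_g$ be the covering space of $X$ corresponding to the centralizer of $g$. Let $S$ be a wedge of 2-spheres or its rationalization. Then $T=H_*(\Omega S)$ is a tensor algebra on generators of degree one.

**Lemma 5.1.** *Let $\alpha\colon X_g\to S^1$ have nonzero degree on $g$, and let $\beta\colon X_g\to S$ be a map. If $\beta_*(s_1\cdots s_k)$ is nonzero in $T/[T,T]$, then $\Delta\iota_*\xi\ne0$ in $H_{k+1}(L_gX)$.*

*Proof.* The map $L_gX_g\to L_gX$ is a homotopy equivalence. Consider the map
$$L_gX_g\to S^1\times LS,\qquad\gamma\mapsto(\alpha\gamma(0),\beta\gamma).$$
Rotating a based loop once moves the first coordinate with degree $\deg(\alpha g)$. The components of $\Omega S^1$ are contractible. Hence the coefficient of $[S^1]$ in the image of $\Delta\iota_*\xi$ is
$$\pm\deg(\alpha g)\,\iota_*\beta_*(s_1\cdots s_k).$$
The kernel of $\iota_*\colon T\to H_*(LS)=HH_*(T)$ is the space $[T,T]$ of graded commutators, so this coefficient is nonzero. ∎

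We will use two words in generators $e_1,e_2$ of $T$.

- The word $e_2e_1^{k-1}$ is nonzero in $T/[T,T]$ for every $k\ge1$, since its cyclic rotations are distinct.
- The word $e_1^k$ is nonzero there for odd $k$, since a rotation multiplies it by $(-1)^{k-1}$.

### 5.2. Three-manifolds

*Proof of Theorem A.* Put $k=j+1$ and $X=Y\times I$. Let $N$ be $Y$ with an open ball removed, shrunk into the interior. It surjects on $\pi_1Y$ and $\pi_2Y$.

The bundle $\partial_1W$ of Theorem 1.1 has fibre $Y\times I$ and is trivialized along the boundary. It therefore defines an element of $\pi_jC(Y)$. By the composition rule, the invariant of this element is $\pm\Delta\iota_*(\xi-\bar\xi)$. It suffices to find infinitely many $\xi$ for which these classes are linearly independent.

*Case (1).* Choose distinct nontrivial elements $a,a'\in\pi_1Y_1$ and a nontrivial element $b\in\pi_1Y_2$. Put
$$g_n=(ab)(a'b)^2(ab)^3(a'b)^n,\qquad n\geq4 .$$
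Cyclically reduced words of length at least two in a free product are conjugate only if they are cyclic permutations of one another. The letters of $g_n$ from $\pi_1Y_1$ form maximal runs of lengths $1,2,3,n$, in this cyclic order. In $g_n^{-1}$ the order is reversed. So the elements $g_n^{\pm1}$ are pairwise nonconjugate. Also $g_n$ is not a proper power, so its centralizer is $\langle g_n\rangle$.

Fix $g=g_n$. The lifts of the connected sum sphere cut $Y_g$ into pieces. The dual graph is the quotient of the Bass–Serre tree by $\langle g\rangle$, which is a cycle with trees attached. All vertices have valence at least two, and those over $Y_1$ have valence at least three. Hence at least two edges leave the cycle, and each leads to an infinite tree.

Let $s_1$ be the sphere of an edge on the cycle, and $s_2$ the sphere of an edge leaving it. There is a closed curve that meets $s_1$ once and misses $s_2$. Both sides of $s_2$ are noncompact, so there is a properly embedded line that meets $s_2$ once. Thus $s_1$ and $s_2$ are independent in $H_2(Y_g)$.

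The noncompact 3-manifold $Y_g$ is homotopy equivalent to a 2-complex. So there is a map $\beta\colon Y_g\to S^2\vee S^2$ with $\beta_*s_i=me_i$ for some $m\neq0$. Let $\alpha$ classify $\pi_1Y_g=\mathbb Z$. Put
$$\xi_n=s_2s_1^{k-1}g_n .$$
By Lemma 5.1, $\Delta\iota_*\xi_n\ne0$. So $\Delta\iota_*(\xi_n-\bar\xi_n)$ is nonzero, and it is supported on the two components indexed by $g_n^{\pm1}$. These components are different for different $n$, so the classes are independent.

*Case (2).* Here $k$ is odd. Let $t$ generate $\pi_1$ and $s$ generate $\pi_2$. Take $\xi_n=s^kt^n$ for $n\ge1$, and apply Lemma 5.1 to the two projections of $S^1\times S^2$. The elements $t^{\pm n}$ are pairwise nonconjugate, so the same argument applies.

*Case (3).* Here $k\equiv3\pmod4$. The double cover is $S^1\times S^2$, and it corresponds to the centralizer of each $t^n$, $n\ge1$. With $\xi_n=s^kt^n$, we again have $\Delta\iota_*\xi_n\neq0$.

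Since $s$ is primitive of odd degree,
$$\bar\xi_n=(-1)^k(-1)^{k(k-1)/2}\,t^{-n}s^k .$$
The element $t$ acts trivially on $s$. Conjugation by an element of order two sends $t$ to $t^{-1}$ and $s$ to $-s$, and $\iota_*$ is invariant under conjugation. Therefore
$$\iota_*\bar\xi_n=(-1)^{k(k-1)/2}\iota_*\xi_n=-\iota_*\xi_n .$$
The invariants are $\pm2\Delta\iota_*\xi_n$. They are nonzero and lie in different components. ∎

*Proof of Corollary B.* Suppose that $Y$ is not aspherical. By the sphere theorem, the prime decomposition and the Poincaré conjecture, $Y$ is one of the manifolds in Theorem A.

Suppose that $Y$ is aspherical. Then $A(Y)\to K(\mathbb Z[\pi_1Y])$ is a rational equivalence. The Farrell–Jones conjecture holds for the torsion-free group $\pi_1Y$ [BFL], so assembly is a rational equivalence. By [WJR], $\pi_*\mathcal C^{\rm Top}(Y)\otimes\mathbb Q=0$. ∎

### 5.3. Closed 4-manifolds

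*Proof of Theorem C.* Put $k=j+1\geq2$, and let $G(X)$ be the monoid of self-homotopy equivalences of $X$. There is an exact sequence
$$\pi_kG(X)\to\pi_k\bigl(G(X)/\mathrm{Homeo}(X)\bigr)\to\pi_kB\mathrm{Homeo}(X).$$
The invariant $\theta$ is a homomorphism on the middle group. The bundles $\partial_1W\to X$ define elements of that group, and their images on the right come from $\pi_kB\mathrm{Diff}(X)$. So it is enough to check two statements:

- (a) the invariants of these bundles span an infinite-dimensional space;
- (b) $\theta$ has finite rank on the image of $\pi_kG(X)$.

*Case (1).* Use the manifold $N$ and the classes $\xi_n$ from Theorem A(1). Their invariants are independent after projecting $X$ to $Y$, which proves (a).

For $k\geq2$ we have $\pi_k\mathrm{Map}(X,S^1)=0$. So every element of $\pi_kG(X)$ is represented by a family of self-equivalences over $S^1$. By Theorem 2.1(4), $\theta$ vanishes on it, which proves (b).

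*Case (2).* Here $k$ is odd. Let $s$ be a fibre. Choose $\alpha\colon X\to S^1$ and an embedded loop $t$ on which $\alpha$ has degree one, such that $t$ meets $s$ in one point. A regular neighbourhood of $s\cup t$ has the form $N\times I$, with $N=(S^2\times I)\natural(S^1\times D^2)$.

Let $z$ be the homology class of a section. The Poincaré dual of $z-\frac12(z\cdot z)s$ has square zero and is nonzero on $s$. It therefore lifts to a map $\beta\colon X\to S^2_{\mathbb Q}$ that is nonzero on $s$.

By Lemma 5.1, the classes $\xi_n=s^kt^n$, $n\geq1$, satisfy $\Delta\iota_*\xi_n\ne0$. The map $\alpha$ distinguishes the conjugacy classes of all the $t^{\pm n}$. This proves (a).

The higher homotopy groups of $X$ are those of $S^2$, so they are finitely generated. By obstruction theory, $\pi_kG(X)$ has a finite filtration whose quotients are subquotients of the groups $H^p(X;\pi_{p+k}X)$. Hence it is finitely generated, which proves (b). ∎

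## 6. Concluding remarks

Our classes come from based loops. The stable theory also has classes that come from nontrivial cycles of base points, and the construction of Lemma 4.1 does not reach them.

**Problem 6.1.** Determine the whole image of $\pi_*C(Y)\otimes\mathbb Q$ in the stable concordance groups of a reducible 3-manifold. Decide also what happens for spherical space forms.

Theorem 1.1 requires the spheres $s_i$ to lie in a common hypersurface. In particular, they have no intersections in $X$.

**Problem 6.2.** Which classes $\Delta\iota_*(s_1\cdots s_kg)$ are realized by $h$-cobordisms on a 4-manifold when the spheres intersect?
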